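\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\FF{\mathbb{F}}
\def\CP{\mathbb{CP}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Ham}{Ham}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\pagestyle{plain}

\title{Spectrally rigid Hamiltonian diffeomorphisms and pseudo-rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a strongly nondegenerate Hamiltonian diffeomorphism of $\CP^n$ is rigid in the spectral norm if and only if it has exactly $n+1$ periodic points. This settles the nondegenerate case of a conjecture of \c{C}ineli, Ginzburg and G\"urel. It follows from an inequality on closed monotone symplectic manifolds, which needs no nondegeneracy: the boundary depth of a map is at most a constant times the spectral norm of any of its iterates. The proof compares two counts in equivariant Floer homology at large prime periods.
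\end{abstract}

\maketitle

\section{Introduction and main results}

A Hamiltonian diffeomorphism $\varphi$ is called \emph{$\gamma$-rigid} if
\[
\liminf_{k\to\infty}\gamma(\varphi^k)=0,
\]
where $\gamma$ is the spectral norm. The problem of describing such maps goes back to Polterovich; see \cite{Po,GG2}. The basic examples are the rotations of $\CP^n$. More generally, Ginzburg and G\"urel proved that every pseudo-rotation of $\CP^n$, that is, every Hamiltonian diffeomorphism with exactly $n+1$ periodic points, is $\gamma$-rigid \cite{GG1}.

We next turn to the converse. \c{C}ineli, Ginzburg and G\"urel conjectured that a Hamiltonian diffeomorphism of $\CP^n$ is $\gamma$-rigid exactly when all its iterates are Morse--Bott and have fixed point sets of total Betti number $n+1$ \cite[Conjecture~(ii)]{CGG2}. For strongly nondegenerate maps, this says that the $\gamma$-rigid maps are the pseudo-rotations. They proved this for $n=1$. In higher dimensions they excluded rigidity for maps with sufficiently many hyperbolic periodic points, and for a $C^\infty$-open and dense set of maps \cite{CGG1,CGG2}. We refer to Alizadeh--Shelukhin \cite{AlS} for recent work on rigidity and invariant sets.

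We prove the conjecture for all strongly nondegenerate maps in every dimension. The main step is to show that, on a monotone manifold, a single finite bar in the Floer barcode of $\varphi$ bounds $\gamma(\varphi^k)$ from below, uniformly in $k$.

The plan of the proof resembles an argument of Asaoka--Shibata \cite{AsS}. They play the periodic points that are forced at all large prime periods against a bound on the Lefschetz numbers of the iterates. Here both sides are ranks in $\ZZ/p$-equivariant Floer homology. By a theorem of Shelukhin \cite{Sh1}, a finite bar of $\varphi$ forces a number of long equivariant bars of $\varphi^p$ which grows linearly in the prime $p$. We show that if $\gamma(\varphi^k)$ is small and $p\equiv1\pmod k$, then this number is bounded independently of $p$.

To obtain the bound, write $p=1+bk$. Inserting $b$ copies of $\varphi^{-k}$ into $\varphi^p$ turns it into $\varphi$, at a small cost in action for each copy. However, any choice of positions destroys the cyclic symmetry. We therefore use all choices at once, and we also allow $r$ further copies of $\varphi^{-k}$ together with $r$ copies of $\varphi^{k}$. These choices form a highly connected poset with a free $\ZZ/p$-action, which can replace the classifying space. Over every element of the poset, the map is $\varphi$.

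Two extreme cases of our inequality are known. The case $k=1$ is the bound of Kislev--Shelukhin \cite{KS}, and we use their method of multiplying by representatives of the unit. The case $\varphi^k=\mathrm{id}$ follows from \cite{Sh1} and is studied by Atallah--Shelukhin \cite{AtS}. We also note that, for manifolds carrying no sphere on which both $\omega$ and $c_1$ are positive, Shelukhin bounded $\gamma(\varphi^p)$ from below along primes $p$, with $\FF_p$ coefficients; see \cite{CGG2,AlS}.

The two main statements are given below. Section~2 proves the inequality on monotone manifolds, and Section~3 deduces the results on rigid maps.

\subsection{Main result for projective spaces}
For a Hamiltonian $K$, put $\bar K(t,x)=-K(-t,x)$, and let $c(K)$ be the spectral invariant of the fundamental class. The spectral norm is
\[
\gamma(\varphi)=\inf\{c(K)+c(\bar K)\mid K\text{ generates }\varphi\}.
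\]
As in \cite{CGG2}, it is taken with coefficients in $\QQ$. We call $\varphi$ \emph{strongly nondegenerate} if all fixed points of all its iterates are nondegenerate.

\begin{thm}\label{thm:CP}
Let $\varphi$ be a strongly nondegenerate Hamiltonian diffeomorphism of $\CP^n$. Then $\varphi$ is $\gamma$-rigid if and only if it has exactly $n+1$ periodic points.
\end{thm}

The following consequence does not mention Floer theory.

\begin{cor}\label{cor:C0}
Let $\varphi$ be a strongly nondegenerate Hamiltonian diffeomorphism of $\CP^n$. Suppose that $\varphi^{k_i}\to\mathrm{id}$ for some $k_i\to\infty$, in the $C^0$-topology or in the Hofer metric. Then $\varphi$ has exactly $n+1$ periodic points.
\end{cor}

\subsection{Main result for monotone manifolds}
We call a closed connected symplectic manifold $(M^{2n},\omega)$ \emph{monotone} if
\[
[\omega]=2\kappa\,c_1(TM)\ \text{ in }H^2(M;\RR),\qquad \omega(\pi_2(M))=a_0\ZZ,
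\]
for some $\kappa,a_0>0$. The \emph{boundary depth} $\beta(\varphi)$ is the supremum of the lengths of the finite bars in the barcode of $\varphi$, for contractible orbits and rational coefficients. It is zero if there is no finite bar.

\begin{thm}\label{thm:main}
Let $\varphi$ be a Hamiltonian diffeomorphism of a monotone manifold. Then there exists $C>0$ such that
\[
\beta(\varphi)\le C\,\gamma(\varphi^k)\qquad\text{for all }k\ge1.
\]
\end{thm}

\begin{cor}\label{cor:perfect}
Let $\varphi$ be a $\gamma$-rigid Hamiltonian diffeomorphism of a monotone manifold $M$. Then $\beta(\varphi^j)=0$ for every $j\ge1$. If $\varphi^j$ has finitely many fixed points, then
\[
\sum_x\dim HF^{\mathrm{loc}}(\varphi^j,x;\QQ)=\dim H_*(M;\QQ),
\]
where $x$ ranges over its contractible fixed points.
\end{cor}

\begin{rmk}
For degenerate maps, the conjecture in \cite{CGG2} also predicts that rigidity forces the Morse--Bott property. We do not prove this. In that case we obtain only the homological conclusion of Corollary~\ref{cor:perfect}.
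\end{rmk}

\section{Proof of Theorem~\ref{thm:main}}

The proof has three parts. We first produce many long bars at a large prime period. We then factor the equivariant complex through a diagram of Floer complexes of $\varphi$. Finally, we show that this diagram has only a bounded number of long bars.

\subsection{Action and index}
We use the standard Floer theory of monotone manifolds \cite{MS}. For a nondegenerate Hamiltonian $K$, the complex $CF_*(K)$ is generated by the capped contractible orbits, where cappings of equal area are identified. It is graded by the Conley--Zehnder index $\mu$, with $[M]$ in degree $n$, and filtered by the action $\cA$. Recapping does not change $\cA-\kappa\mu$, and each $CF_j(K)$ is finite-dimensional. The superscript $<t$ denotes the part of action less than $t$. For a $1$-periodic Hamiltonian $H$, we write $H^{(p)}$ for $H$ regarded on $\RR/p\ZZ$.

\begin{lemma}\label{lem:strip}
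For every $H$ there exists $R>0$ such that
\begin{equation}\label{eq:strip}
|\cA(x)-\kappa\mu(x)|\le Rp
\end{equation}
for all $p\ge1$ and all nondegenerate capped $p$-periodic orbits $x$ of all Hamiltonians sufficiently $C^2$-close to $H$.
\end{lemma}

\begin{proof}[\bf Proof of Lemma~\ref{lem:strip}]
Choose a Hermitian connection on $TM$ with first Chern form $\varrho$. Then $\omega-2\kappa\varrho=d\eta$ for some $1$-form $\eta$. Let $v$ be the capping of $x$. In a parallel frame along $x$, the linearized flow solves a linear equation with bounded coefficients. Hence $\mu(x)=-2\int v^*\varrho+O(p)$. Also $\cA(x)=-\int v^*\omega+O(p)$ and $\int_x\eta=O(p)$. All constants depend only on a $C^2$-bound for the Hamiltonian, so Stokes' theorem gives \eqref{eq:strip}.
\end{proof}

The ends of a finite bar are actions of generators of consecutive degrees. Thus, over any field, the boundary depth $\beta$ of a nondegenerate $H$ satisfies
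\begin{equation}\label{eq:beta}
\beta\le 2R+\kappa .
\end{equation}

\subsection{Long bars at a large prime period}
Until Section~\ref{sec:end}, $H$ generates a strongly nondegenerate map $\varphi$ and satisfies \eqref{eq:strip}. We fix an odd prime $p$, put $G=\ZZ/p$, and use coefficients in $\FF_p$.

The group $G$ acts on loops of period $p$ by time translation. We recall the equivariant Floer complex of \cite{Se2,SZ,Sh1}, with the sign of the grading reversed. It is
\[
C=\prod_{i\ge0}CF_*(H^{(p)})\,e_i,\qquad \deg(xe_i)=\mu(x)-i .
\]
It is the Floer complex parametrized by an invariant Morse function on $S^\infty$, and $e_i$ corresponds to the critical points of index $i$. Its differential $\mathsf d$ has degree $-1$, does not decrease $i$, and does not increase the action. It commutes with recapping and with the map $u:e_i\mapsto e_{i+2}$. For odd $m$, the quotient $C(m)$ of $C$ by the terms with $i>m$ is the complex parametrized by $S^m$.

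The \emph{Tate complex} $\widehat C$ is obtained by allowing all $i\in\ZZ$. In each degree, its chains are sums with finitely many terms above any given action level.

\begin{thm}[{\cite[proof of Theorem~D]{Sh1}}]\label{thm:tate}
Let $\beta_1,\dots,\beta_l$ be the lengths of the finite bars of $CF_*(H;\FF_p)$, listed up to recapping. Then the finite bars of $\widehat C$, listed up to recapping and multiplication by $u$, have lengths $p\beta_1,\dots,p\beta_l$, each occurring twice.
\end{thm}

In \cite{Sh1} the Tate complex is taken over a Novikov field with coefficients in $\FF_p((u))$. This gives the same bar lengths. Indeed, $\mathsf d$ is homogeneous, so $u$ can be eliminated by rescaling the generators and the Novikov variable.

\begin{prop}\label{prop:lower}
Let $\beta$ be the boundary depth of $H$ over $\FF_p$. Let $0<\Delta<p\beta$, and let $m\ge(4R/\kappa+1)p+3$ be odd. Then there exist a degree $N$ and a finite-dimensional space $Z$ of cycles in $C_N^{<0}$ such that:
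\begin{itemize}
\item[(1)] $\dim Z\ge (p\beta-\Delta)/a_0-2$;
\item[(2)] every element of $Z$ is a boundary in $C$;
\item[(3)] no nonzero element of $Z$ is a boundary in $C(m)^{<\Delta}$.
\end{itemize}
\end{prop}

\begin{proof}[\bf Proof of Proposition~\ref{prop:lower}]
By Theorem~\ref{thm:tate}, $\widehat C$ has a bar of length $p\beta$ in some degree $N$. Multiplying by a power of $u$, we may assume that
\[
-Rp/\kappa-2<N+1\le -Rp/\kappa .
\]
A recapping combined with a suitable power of $u$ preserves the degree. Hence all translates of this bar by $a_0\ZZ$ occur in degree $N$. At least $(p\beta-\Delta)/a_0-2$ of them contain $[0,\Delta]$ in their interior. We obtain as many chains $y_j\in\widehat C_{N+1}$ whose boundaries $z_j=\mathsf dy_j$ lie in $\widehat C^{<0}$ and are independent in $H_N(\widehat C^{<\Delta})$.

Discard the terms of $y_j$ of negative action. This changes $z_j$ by a boundary in $\widehat C^{<0}$. By \eqref{eq:strip}, each remaining term $xe_i$ has $i=\mu(x)-N-1\ge0$. Thus $y_j\in C$, and the span $Z$ of the $z_j$ satisfies (1) and (2).

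By \eqref{eq:strip} and \eqref{eq:beta}, a generator $xe_i$ of degree $N$ or $N+1$ and of action less than $\Delta$ has
\[
i\le\mu(x)-N\le(\beta+2R)p/\kappa+3\le m .
\]
So $C^{<\Delta}$ and $C(m)^{<\Delta}$ coincide in these two degrees. This proves (3).
\end{proof}

\subsection{Inserting an almost trivial iterate}\label{sec:insert}
Fix $k\ge1$ and $\eps>0$. We assume that $p=1+bk$ and that we are given the following data:
\begin{itemize}
\item a Hamiltonian $L^+$ generating $\varphi^k$, and $L^-=\overline{L^+}$;
\item cycles $e^\pm\in CF_n^{<\eps/2}(L^\pm)$ representing $[M]$.
\end{itemize}
After a reparametrization, which changes neither actions nor indices, $H$ and $L^\pm$ vanish near integer times.

Fix an integer $\ell\geq 1$ and an odd positive integer $m\le\ell p$. In the part of $\RR/p\ZZ$ where $H^{(p)}$ vanishes, choose a $G$-invariant family of disjoint closed intervals $I_a$, $a\in A=A^+\sqcup A^-$. We arrange them in adjacent pairs, each consisting of one interval from $A^+$ followed by one from $A^-$. We take $\ell+1$ pairs near each integer. Thus the set $\Pi$ of pairs has $(\ell+1)p$ elements.

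For $a\in A^\pm$, let $L_a$ be $L^\pm$ reparametrized so that it runs during $I_a$. For $x\subset A$, put
\[
w_x=H^{(p)}+\sum_{a\in x}L_a .
\]
For $j\ge0$, let $P_j$ be the poset, ordered by inclusion, of all $x\subset A$ with
\[
|x\cap A^+|=r,\qquad |x\cap A^-|=b+r,\qquad 0\le r\le j.
\]
We call $r$ the \emph{rank} of $x$, and we put $P=P_{m+1}$. For $x\in P$, the Hamiltonian $w_x$ generates $\varphi^{p+kr-k(b+r)}=\varphi$. A $G$-invariant subset of $A^\pm$ has cardinality divisible by $p$. Since $0<b<p$, the group $G$ acts freely on $P$.

\begin{lemma}\label{lem:poset}
For $j\le m+1$, the order complex $|P_j|$ is $(j-1)$-connected. If $x\in P$ has rank $r$, then the cohomology of the pair $(|P_{\le x}|,|P_{<x}|)$ is concentrated in degree $r$.
\end{lemma}

\begin{proof}[\bf Proof of Lemma~\ref{lem:poset}]
Rank-selected Boolean lattices are shellable \cite{Bj}, and hence homotopy Cohen--Macaulay. The Segre product of two such posets of the same rank, which consists of the pairs of elements of equal rank, is again homotopy Cohen--Macaulay \cite[Theorem~1]{BW}. We have $|A^\pm|\ge b+m+1$, so $P_j$ is such a product, of dimension $j$. Hence it is $(j-1)$-connected.

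For $r\ge1$, the poset $P_{<x}$ is also such a product, of dimension $r-1$. It is therefore a wedge of $(r-1)$-spheres up to homotopy. For $r=0$ it is empty. Since $|P_{\le x}|$ is a cone, the second assertion follows.
\end{proof}

We now build a homotopy coherent diagram of Floer complexes, in the manner of \cite{HLS,Pa}. Let $O$ be a finite poset with a free $G$-action, and let $\lambda$ be an equivariant order-preserving map from $O$ to the subsets of $A$. We assume that all $w_{\lambda(o)}$ are nondegenerate. Choose regular almost complex structures equivariantly in $o\in O$, and set
\[
V_o=CF_*(w_{\lambda(o)}),\qquad V_o^{<t}=CF_*^{<t+|\lambda(o)|\eps/2}(w_{\lambda(o)}).
\]

For $a\in A^\pm$, fix a flat Hamiltonian connection on the strip $\RR\times I_a$ with one puncture at height $s=0$. We require it to be trivial near the boundary and for $s\le-1$, to equal $L_a\,dt$ for $s\ge1$, and to have an input end labelled by $L^\pm$ at the puncture. This is the usual model for the pair-of-pants product. We use the same model for all $a$ in a $G$-orbit.

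Consider a chain $o_0<\dots<o_d$ with $d\geq 1$, and heights $s_1\le\dots\le s_d$ up to translation. Start with the Floer cylinder of $w_{\lambda(o_0)}$. For each $a\in\lambda(o_i)\setminus\lambda(o_{i-1})$, insert the model at height $s_i$. Choose almost complex structures on these fibrations by induction on $d$, compatibly with the faces $s_i=s_{i+1}$ and with the breaking $s_{i+1}-s_i\to\infty$. At the punctures, use those defining $CF_*(L^\pm)$. Since $G$ acts freely on chains, we may choose generically for one chain in each orbit and transport the choice by $G$.

Counting rigid holomorphic sections, with $e^\pm$ as the inputs at the punctures, gives equivariant maps
\[
f(o_0,\dots,o_d):V_{o_0}\to V_{o_d}
\]
of degree $d-1$. We let $f(o)$ be the Floer differential. The inputs $e^\pm$ have even degree in the grading for which the product has degree zero, so their order does not matter.

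The connections are flat, so the action of the output is at most the sum of the actions of the inputs. Hence these maps preserve the filtrations $V^{<t}$. The strips are disjoint, so punctures never collide. Monotonicity excludes sphere bubbles from moduli spaces of dimension at most one. Since $e^\pm$ are cycles, the ends of the one-dimensional moduli spaces give
\[
\sum_{0<i<d}\pm f(o_0,\dots,\widehat{o_i},\dots,o_d)+\sum_{0\le i\le d}\pm f(o_i,\dots,o_d)f(o_0,\dots,o_i)=0,
\]
with the usual simplicial signs.

The \emph{total complex} of the diagram consists, in degree $N$, of the equivariant functions $z$ assigning to each chain an element $z(o_0,\dots,o_d)\in V_{o_d}$ of degree $N+d$. Its differential is
\begin{equation}\label{eq:tot}
\begin{split}
(\mathsf dz)(o_0,\dots,o_d)={}&\sum_{i\le d}\pm f(o_i,\dots,o_d)\,z(o_0,\dots,o_i)\\
&+\sum_{i<d}\pm z(o_0,\dots,\widehat{o_i},\dots,o_d).
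\end{split}
\end{equation}
It inherits the action filtration.

When $\lambda\equiv\emptyset$, only the almost complex structures vary. The total complex $C_{|O|}$ is then the simplicial model for the parametrized Floer complex of $H^{(p)}$ over $|O|/G$; see \cite{Hu,HLS}. We use two standard properties of it.
\begin{itemize}
\item[(F1)] A $G$-map $X\to X'$ of finite free $G$-complexes induces a filtered chain map $C_{X'}\to C_X$, functorially up to filtered homotopy. Equivariantly homotopic maps induce homotopic chain maps. For odd $j$, the complex $C_{S^j}$ is filtered homotopy equivalent to $C(j)$, compatibly with the inclusions of spheres.
\item[(F2)] Let $QC$ be a Morse complex of $M$ with Novikov coefficients. If the action is forgotten, the PSS maps $QC\to V_o$ extend to a morphism from the constant diagram $QC$ with trivial $G$-action. This gives a chain map $C^*(|O|/G)\otimes QC\to C_{|O|}$.
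\end{itemize}
Property (F1) comes from the contractibility of the space of almost complex structures, on which the action does not depend. The simplicial and Morse models are compared by a Morse function whose critical points are the barycenters of a triangulation. Property (F2) is the equivariant PSS map. It is constructed as above, with discs in place of cylinders.

We apply the construction to $O=P\times\{0<1<2\}$, with
\[
\lambda(x,0)=\emptyset,\qquad\lambda(x,1)=x,\qquad\lambda(x,2)=A .
\]
Let $\cC_i$ be the total complex over $P\times\{i\}$. In particular, $\cC_0=C_{|P|}$. Let $\cF^r\cC_i$ consist of the functions which vanish on all chains whose last element has rank less than $r$. By \eqref{eq:tot}, this is a subcomplex. The diagram over $O$ gives chain maps
\[
\cC_0\xrightarrow{\ \alpha\ }\cC_1\xrightarrow{\ \alpha'\ }\cC_2
\]
which preserve both filtrations. Their composition is filtered homotopic to the map $\alpha''$ given by the diagram over $P\times\{0,2\}$.

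Over each pair of intervals, $w_A$ runs through a path and then retraces it. An equivariant gauge transformation therefore identifies $w_A$ with $H^{(p)}$, preserving action and index. Choosing the almost complex structures accordingly, we have
\begin{equation}\label{eq:C2}
\cC_2^{<t}=\cC_0^{<t+|\Pi|\eps}.
\end{equation}

\begin{lemma}\label{lem:cancel}
Under \eqref{eq:C2}, the map $\alpha'\alpha$ induces the same map on homology as the inclusion $\cC_0^{<t}\subset\cC_0^{<t+|\Pi|\eps}$.
\end{lemma}

\begin{proof}[\bf Proof of Lemma~\ref{lem:cancel}]
It suffices to consider $\alpha''$, for which all punctures lie at the same height. After the gauge transformation, the fibration is that of $H^{(p)}$ outside disjoint discs indexed by $\Pi$. Each disc contains one pair of punctures.

Let $h$ be a $C^2$-small Morse function, and put $U=CF_*(h)^{\otimes\Pi}$, where $G$ permutes the factors. Replace each disc by an input end labelled by $h$. Counting over the same parameter spaces gives a chain map $\Theta$ from the total complex of the diagram $V_{(x,0)}\otimes U$ to $\cC_0$. It raises the action by an amount which tends to zero with $h$. This error is absorbed by the strict inequalities $\cA(e^\pm)<\eps/2$.

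Stretch the necks around the discs. By the gluing theorem, $\alpha''$ is filtered homotopic to $\Theta(\,\cdot\otimes c_1^{\otimes\Pi})$, where $c_1\in CF_n(h)$ is the product of $e^+$ and $e^-$. In the same way, starting from unpunctured discs, the inclusion is filtered homotopic to $\Theta(\,\cdot\otimes c_0^{\otimes\Pi})$, where $c_0$ is the PSS cycle of $[M]$.

Both $c_0$ and $c_1$ represent $[M]$ and have action less than $\eps$. The boundary depth of $h$ is arbitrarily small. Hence $c_1-c_0=\partial c$ for a chain $c$ of action less than $\eps$. The chains $c_0,c_1,c$ define an equivariant chain map from the cellular chains of the cube $[0,1]^\Pi$ to $U^{<|\Pi|\eps}$. The cube is contractible and $G$ acts freely on $|P|$. Thus the constant maps from $|P|$ to the corners $(0,\dots,0)$ and $(1,\dots,1)$ are equivariantly homotopic. It follows that $c_0^{\otimes\Pi}$ and $c_1^{\otimes\Pi}$ are cohomologous in $C^*(|P|;U^{<|\Pi|\eps})^G$. Taking the cup product with a cycle of $\cC_0^{<t}$ and applying $\Theta$ proves the lemma.
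\end{proof}

\subsection{The rank argument}
Fix $x_0\in P$ and put
\[
Q^{<s}=HF^{<s+b\eps/2}(w_{x_0}),\qquad Q=HF(w_{x_0}).
\]
For $s\le s'$, we denote by $\iota$ the natural map $Q^{<s}\to Q^{<s'}$.

\begin{lemma}\label{lem:edge}
For $x\in P$ of rank $r$, there are isomorphisms $H(V_{(x,1)}^{<t})\cong Q^{<t+r\eps}$, natural in $t$, with the following properties. The group $G$ acts as the identity of $Q^{<t+r\eps}$. If $x<y$ and $y$ has rank $r+1$, then $f((x,1),(y,1))$ induces
\[
\iota:Q^{<t+r\eps}\to Q^{<t+(r+1)\eps}.
\]
\end{lemma}

\begin{proof}[\bf Proof of Lemma~\ref{lem:edge}]
The paths generated by $L^+$ and $H^{(k)}$ differ by an element of $\pi_1(\Ham(M))$, which is central in the universal cover. Hence all $w_x$ with $x\in P$ define the same element of the universal cover. They also have the same mean value. Cutting the circle at time $0$, we therefore identify their filtered Floer homologies, preserving action and index.

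Cutting at another time changes this identification by conjugation with a power of $\varphi$. Conjugation with $\varphi$ acts trivially on the filtered Floer homology of $\varphi$, since it is the full rotation of loops in the mapping torus. This proves the assertion about $G$.

The map for $x<y$ is defined by a flat fibration over a cylinder with two punctures. Enclose them in a disc. The holonomy around it is trivial, because the holonomies at the punctures are inverse to each other and commute with $\varphi$. By gluing, the map is the product with a class in $HF^{<\eps}(0)$, followed by the isomorphism given by a flat cylinder. This class is the product of conjugates of $e^+$ and $e^-$ by powers of $\varphi$, so it represents $[M]$. Since $HF^{<\eps}(0)\to HF(0)$ is injective, it is the unit. The product with it is therefore $\iota$. The parallel transport along the flat cylinder is a power of $\varphi$, so the isomorphism is the identification above.
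\end{proof}

Put $Y=|P|/G$ and
\[
W^r=\Bigl(\bigoplus_{\operatorname{rank}x=r}H^r(|P_{\le x}|,|P_{<x}|)\Bigr)^G .
\]
By Lemma~\ref{lem:poset}, the spectral sequence of the rank filtration on $C^*(Y)$ has a single row $(W^*,\delta)$, which therefore computes $H^*(Y)$. Since $|P|$ is $m$-connected,
\begin{equation}\label{eq:HY}
H^r(W,\delta)=H^r(BG;\FF_p)\cong\FF_p\qquad(0\le r\le m).
\end{equation}

By \eqref{eq:tot}, the functions supported on chains ending in $x$ form, in $\cF^r/\cF^{r+1}$, the tensor product of $V_{(x,1)}$ with $C^*(|P_{\le x}|,|P_{<x}|)$. The only term which raises the rank by exactly one is $f((x,1),(y,1))$, for $x<y$ of consecutive ranks. By Lemma~\ref{lem:edge}, the spectral sequence of $\cF$ on $\cC_1^{<t}$ thus has, in total degree $N$,
\begin{equation}\label{eq:E1}
E_1^r(t)=W^r\otimes Q_{N+r}^{<t+r\eps},\qquad d_1=\delta\otimes\iota .
\end{equation}

\begin{lemma}\label{lem:degenerate}
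For $t=\infty$, this spectral sequence degenerates at $E_2=H^*(Y)\otimes Q$.
\end{lemma}

\begin{proof}[\bf Proof of Lemma~\ref{lem:degenerate}]
Consider the chain maps
\[
C^*(Y)\otimes QC\longrightarrow\cC_0\xrightarrow{\ \alpha\ }\cC_1,
\]
where the first one is given by (F2). Both preserve the rank filtration. Both induce isomorphisms on $E_1$, because the PSS map and the products with $e^\pm$ are isomorphisms on unfiltered homology. The spectral sequence of the tensor product degenerates at $E_2$, since that of $C^*(Y)$ does.
\end{proof}

The next estimate is the counterpart of the bound on Lefschetz numbers in \cite{AsS}. Let $\nu$ be the number of fixed points of $\varphi$, and put
\[
B=\nu(8R/\kappa+5).
\]
Note that $B$ does not depend on $p$.

\begin{prop}\label{prop:upper}
Suppose that $\eps\le\kappa/4$. Let $Z$ be a finite-dimensional vector space with a linear map to the cycles of degree $N$ in $\cC_1^{<0}$. Assume that its image consists of boundaries in $\cC_1$. Then there is a subspace of codimension at most $B$ whose image consists of cycles homologous, in $\cC_1^{<2(m+1)\eps}$, to cycles in $\cF^{m+1}$.
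\end{prop}

\begin{proof}[\bf Proof of Proposition~\ref{prop:upper}]
Let $T_j(s)$ be the kernel of $Q_j^{<s}\to Q_j$. The Hamiltonians $w_{x_0}$ and $H$ generate the same map. Hence their filtered Floer homologies agree up to constant shifts of action and degree \cite{Se1}. It follows that $\dim T_j(s)\le\nu$. If $T_j(s)\ne0$, there are a generator of degree $j$ below the level in question and a generator of degree $j+1$ which is not below it. By \eqref{eq:strip}, this forces $s-\kappa j$ to lie in a fixed interval $J$ of length $2R+\kappa$.

Put $t_r=2r\eps$. We construct subspaces $Z=Z_0\supset\dots\supset Z_{m+1}$ such that each element of $Z_r$ is represented, linearly and up to a boundary in $\cC_1^{<t_r}$, by a cycle in $\cF^r\cC_1^{<t_r}$.

Let $r\le m$, let $z$ be such a cycle, and let $\xi\in E_1^r(t_r)$ be its class. Put $s_r=t_r+(r+1)\eps$. By \eqref{eq:E1}, the element
\[
\xi'=(1\otimes\iota)\xi\in W^r\otimes Q_{N+r}^{<s_r}
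\]
is closed under $\delta\otimes1$. By \eqref{eq:HY}, its cohomology class is an element $o(z)\in Q_{N+r}^{<s_r}$. The image of $o(z)$ in $Q_{N+r}$ is the class of $z$ in $E_2^r(\infty)$. This class vanishes by Lemma~\ref{lem:degenerate}, since $z$ is a boundary in $\cC_1$. We obtain a linear map
\[
o:Z_r\to T_{N+r}(s_r).
\]
Let $Z_{r+1}$ be its kernel.

If $o(z)=0$, then $\xi'=(\delta\otimes1)\zeta$ for some $\zeta\in W^{r-1}\otimes Q_{N+r}^{<s_r}$. Since $s_r=t_{r+1}+(r-1)\eps$, the element $\zeta$ belongs to $E_1^{r-1}(t_{r+1})$. Moreover, $d_1\zeta$ is the image of $\xi$ in $E_1^r(t_{r+1})$. Hence $z$ is homologous in $\cC_1^{<t_{r+1}}$ to a cycle in $\cF^{r+1}$. Making this choice on a basis of $Z_{r+1}$ completes the inductive step.

Finally, $s_r-\kappa(N+r)$ decreases by $\kappa-3\eps\ge\kappa/4$ at each step. It therefore lies in $J$ for at most $8R/\kappa+5$ values of $r$. For these values the dimension drops by at most $\nu$, and for all others $Z_{r+1}=Z_r$.
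\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:end}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
Let $H$ generate $\varphi$, and let $R$ be given by Lemma~\ref{lem:strip}. Choose an integer $\ell>4R/\kappa+1$. We prove the inequality with $C=3\ell+1$.

Fix $k$. Both $\beta(\varphi)$ and $\gamma(\varphi^k)$ are continuous in $H$, and strongly nondegenerate maps are $C^\infty$-dense. Since $R$ is locally uniform, we may assume that $\varphi$ is strongly nondegenerate. Put $\beta=\beta(\varphi)$ and take $\eps>\gamma(\varphi^k)$. It suffices to show that $\beta\le(3\ell+1)\eps$. If $\eps>\kappa/4$, this follows from \eqref{eq:beta}. We therefore assume that $\eps\le\kappa/4$.

Choose $L^+$ generating $\varphi^k$ with $c(L^+)+c(L^-)<\eps$. After adding a constant to $L^+$, we have $c(L^\pm)<\eps/2$. Choose rational cycles $e^\pm$ of action less than $\eps/2$ representing $[M]$.

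The Floer complexes and the PSS cycles are defined over $\ZZ$. Thus, for all but finitely many primes $p$, the cycles $e^\pm$ reduce modulo $p$ to representatives of $[M]$. Up to recapping, the barcode of $H$ is determined by the ranks of finitely many integer matrices. Hence its boundary depth over $\FF_p$ equals $\beta$ for all large $p$.

By Dirichlet's theorem, there are arbitrarily large primes $p\equiv1\pmod k$. Take such a prime, and let $m$ be the odd member of $\{\ell p-1,\ell p\}$. For large $p$, we have $m\ge(4R/\kappa+1)p+3$. Carry out the construction of Section~\ref{sec:insert}, and put
\[
\Delta=2(m+1)\eps+|\Pi|\eps\le(3\ell+1)p\eps+2\eps .
\]

\begin{samepage}
We claim that
\begin{equation}\label{eq:final}
p\beta\le\Delta+a_0(B+2).
\end{equation}
\end{samepage}
We may assume that $\Delta<p\beta$. Let $Z$ be given by Proposition~\ref{prop:lower}. A classifying map $|P|\to S^\infty$ induces, by (F1), a filtered chain map $\pi:C\to\cC_0$. The cycles in $\alpha\pi(Z)$ lie in $\cC_1^{<0}$ and are boundaries in $\cC_1$. Let $Z'\subset Z$ be the subspace of codimension at most $B$ given by Proposition~\ref{prop:upper}, and let $z\in Z'$.

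Applying $\alpha'$ and Lemma~\ref{lem:cancel}, we see that $\pi(z)$ is homologous in $\cC_0^{<\Delta}$ to a cycle in $\cF^{m+1}$. Hence $\pi(z)$ is a boundary in
\[
(\cC_0/\cF^{m+1})^{<\Delta}=C_{|P_m|}^{<\Delta}.
\]
Since $|P_m|$ is $(m-1)$-connected, there is a $G$-map $S^m\to|P_m|$. Its composition with the classifying map is equivariantly homotopic to the inclusion $S^m\subset S^\infty$. By (F1), $z$ is a boundary in $C(m)^{<\Delta}$. Proposition~\ref{prop:lower}(3) gives $z=0$. Thus $\dim Z\le B$, and Proposition~\ref{prop:lower}(1) gives \eqref{eq:final}.

Dividing \eqref{eq:final} by $p$ and letting $p\to\infty$, we obtain $\beta\le(3\ell+1)\eps$.
\end{proof}

\section{Proof of Theorem~\ref{thm:CP}}

We first apply Theorem~\ref{thm:main} to each iterate of a rigid map.

\begin{proof}[\bf Proof of Corollary~\ref{cor:perfect}]
Fix $j\ge1$, and let $C_j$ be the constant of Theorem~\ref{thm:main} for $\varphi^j$. By the triangle inequality,
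\[
\beta(\varphi^j)\le C_j\,\gamma(\varphi^{jk})\le jC_j\,\gamma(\varphi^k)
\]
for every $k\ge1$. Since $\varphi$ is $\gamma$-rigid, $\beta(\varphi^j)=0$.

For a map with finitely many fixed points, the sum of the dimensions of the local Floer homology groups equals $\dim H_*(M;\QQ)$ plus twice the number of finite bars, counted up to recapping \cite{Sh1}. The map $\varphi^j$ has no finite bars, so the formula follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:CP}]
Suppose that $\varphi$ is $\gamma$-rigid. The manifold $\CP^n$ is monotone and simply connected, and the local Floer homology of a nondegenerate fixed point has dimension one. Hence Corollary~\ref{cor:perfect} gives
\[
\#\Fix(\varphi^j)=n+1\qquad\text{for all }j\ge1.
\]
Since $\Fix(\varphi)\subset\Fix(\varphi^j)$, every periodic point is one of the $n+1$ fixed points of $\varphi$.

Conversely, a Hamiltonian diffeomorphism of $\CP^n$ with exactly $n+1$ periodic points is $\gamma$-rigid by \cite[Corollary~5.2]{GG1}.
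\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor:C0}]
The spectral norm is bounded above by the Hofer norm, and it is $C^0$-continuous on $\Ham(\CP^n)$ by \cite{Sh2}. In either case $\varphi$ is $\gamma$-rigid, and Theorem~\ref{thm:CP} applies.
\end{proof}

\end{document}
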